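\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem*{ThS}{Theorem S}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem{Def}{Definition}
\newcommand{\bpr}{\noindent{\bf Proof.} }
\def\bs{~\hfill\rule{7pt}{7pt}\medskip}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\e{\varepsilon}
\def\f{\varphi}
\def\s{\sigma}
\def\db{\bar\partial}
\def\oD{\overline D}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rat}{Rat}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}\bigskip}

\begin{document}

\title{\bf Hulls of Yosida's Normal Functions and Meromorphic Functions on Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

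\begin{abstract}
We determine which free minimal actions of $\C$ are generated by the shifts of a meromorphic function with bounded spherical derivative. They are exactly the actions of finite mean dimension that carry a class $c\in H^2(X,\Q)$ which is positive on all invariant measures and satisfies $c^2=0$.

The proof rests on a Riemann existence theorem for arbitrary compact laminations by Riemann surfaces. A continuous map to $\PP^N$, holomorphic and nonconstant on each leaf, exists if and only if some positive rational class satisfies $c^{N+1}=0$. In finite dimension we also prove an Oka principle: every continuous map to $\PP^N$ of large enough degree is homotopic to a holomorphic one. For free minimal actions any positive degree is enough. For laminations without invariant measures no condition is needed.
\end{abstract}

\bigskip

K.~Yosida \cite{Y} called a meromorphic function $f$ in $\C$ normal if its shifts $f(z+h)$, $h\in\C$, form a normal family, or, what is the same, if its spherical derivative is bounded. The closure of this family is the {\it hull} of $f$. It is a {\it flow}, that is, a compact metric space with a continuous action $x\mapsto x+z$ of the group $\C$. The function is of the first category if its hull contains no constants.

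The hull records the way in which $f$ repeats itself. It is a two-dimensional torus for an elliptic function, and a compact group for an almost elliptic function of Sunyer-i-Balaguer. It is {\it minimal} (all orbits are dense) exactly when $f$ is uniformly recurrent. A minimal hull is {\it free} (all stabilizers are trivial) exactly when $f$ has no periods.

S.~Favorov \cite{F} described the zeros and poles of the functions of the first category, and constructed the first almost elliptic functions that are not elliptic. Behind these examples stands a general question: {\it which kinds of recurrence can a meromorphic function have?} In the measurable and Borel settings every free action carries nonconstant entire functions (B.~Weiss \cite{W}; K.~Slutsky, M.~Sodin and A.~Wennman \cite{SSW}). In the topological setting there are restrictions. For example, every hull has finite mean dimension (M.~Gromov \cite{Gr}; see also \cite{E}, \cite{T2}). We answer the question for all uniformly recurrent functions without periods.

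The main step is to find one meromorphic function on a given flow. This is a case of the Riemann existence problem for laminations, studied by \'E.~Ghys \cite{Gh}, M.~Gromov \cite{Gr} and B.~Deroin \cite{De}. Under suitable hypotheses these authors construct many holomorphic sections of positive line bundles. Hence they obtain maps to $\PP^N$ for large $N$, and meromorphic functions which may have points of indeterminacy. General position removes the common zeros of $N+1$ sections only in dimension less than $2N+2$. For $N=1$ this includes foliations of 3-manifolds, where D.~Calegari \cite{Ca} proved that tautness is equivalent to the existence of a leafwise branched covering of the sphere. A normal function admits no indeterminacy on its hull, and the hull may have any dimension, finite or infinite.

We remove the indeterminacy with the help of a theorem of G.~Segal. Let $\Rat_d$ be the space of holomorphic maps $\PP^1\to\PP^N$ of degree $d$ that take $\infty$ to $[1:0:\dots:0]$, and let $\Omega_d$ be the corresponding space of continuous maps. A map is {\it $k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

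\begin{ThS}[\cite{Se}]
The inclusion $\Rat_d\to\Omega_d$ is $(2N-1)d$-connected.
\end{ThS}

The plan of the paper is the following.

In \S1 we fix the terminology and prove two general position lemmas.

In \S2 we construct sections with prescribed zeros. We also show that a map can be made holomorphic once its poles form a positive divisor with enough multiple points.

In \S3 we use Theorem S to deform a continuous map until its poles form a positive divisor. This is the central part of the paper.

In \S4 we prove that {\it a lamination has a holomorphic map to $\PP^N$, nonconstant on all leaves, if and only if it has a positive rational class $c$ with $c^{N+1}=0$} (Theorem \ref{exist}). Then we prove the Oka principle (Theorem \ref{oka}).

In \S5 we prove that {\it a free minimal flow is the hull of a normal function if and only if it has finite mean dimension and a positive rational class $c$ with $c^2=0$} (Theorem \ref{hull}).

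In \S6 we give examples.

\sect{\S1. Laminations, transversals and generic sections}

For the basic facts on laminations see \cite{CC}, \cite{Gh}. A {\it lamination} is a compact metric space $X$ covered by open charts $\Delta\times S$, where $\Delta\subset\C$ is a disc and $S$ is locally compact. The transition maps locally have the form $(z,t)\mapsto(h(z,t),\tau(t))$, with $h$ holomorphic in $z$. The discs $\Delta\times\{t\}$ glue together into Riemann surfaces, the {\it leaves}. No transverse smoothness is assumed. A free flow is a lamination: every point lies on a local cross-section $S$, and for any $R$ the map $(z,t)\mapsto t+z$, $|z|<R$, is a chart if $S$ is small enough.

A map on $X$ is {\it holomorphic} if it is continuous on $X$ and holomorphic on each leaf. It is {\it nondegenerate} if it is constant on no leaf. {\it Smooth} means that all derivatives along the leaves exist and are continuous on $X$. Forms and connections are taken along the leaves. Smooth partitions of unity exist, so every complex line bundle has a smooth structure and smooth unitary connections. We fix a smooth conformal metric on the leaves, the Euclidean one in the case of a flow. Throughout, $N\ge1$, $\dim$ is the covering dimension, and cohomology is \v Cech cohomology.

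The letter $\mu$ always denotes a nonzero invariant transverse measure. It integrates 2-forms and annihilates the exact ones. Let $|\mu|$ be the integral of the area form. For a flow, $\mu$ corresponds to an invariant measure on $X$ of mass $|\mu|$. If a line bundle $L$ has a unitary connection with curvature $\Theta$, put
$$
\deg_\mu L=\frac1{2\pi}\int i\Theta\,d\mu .
$$
This number depends only on $c_1(L)$ and extends linearly to $H^2(X,\Q)$. For a continuous map $g:X\to\PP^N$ put $\deg_\mu g=\deg_\mu g^*\mathcal O(1)$.

\begin{Def}
A class $c\in H^2(X,\Q)$ is positive if $\deg_\mu c>0$ for all $\mu$.
\end{Def}

If there are no invariant transverse measures, every class is positive.

\begin{Pro}[D.~Sullivan \cite{Su2}]\label{sul}
If $\omega$ is a smooth real 2-form and $\int\omega\,d\mu>0$ for all $\mu$, then $\omega+d\alpha>0$ for some smooth real 1-form $\alpha$.
\end{Pro}

\bpr Otherwise the Hahn--Banach theorem separates the forms $\omega+d\alpha$ from the open cone of positive forms. The separating functional is a nonzero positive closed current, that is, an invariant transverse measure. It is nonpositive on $\omega$, a contradiction.\bs

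In particular, a positive class satisfies $\deg_\mu c\ge\e|\mu|$ with $\e>0$ independent of $\mu$.

A {\it system} $s=(s_0,\dots,s_N)$ consists of continuous sections of a line bundle $L$ without common zeros. It defines a map $[s]:X\to\PP^N$, and every continuous map $g$ arises in this way with $L=g^*\mathcal O(1)$. A {\it deformation} of $s$ is a homotopy through systems. We write $s^k=(s_0^k,\dots,s_N^k)$.

\begin{Def}
A continuous section $\s$ is divisorial at $x$ if near $x$ it has the form $\s=Qu$, where $u$ is a continuous section without zeros and $Q(z,t)$ is a monic polynomial in $z$ with continuous coefficients. It is divisorial if this holds at every point.
\end{Def}

By Weierstrass' preparation theorem, this property and the multiplicities of the zeros do not depend on the chart. For the same reason a holomorphic section is divisorial if it vanishes identically on no leaf. The points where a section is divisorial form an open set.

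A {\it box} is a compact set $\oD\times T$ in a chart, where $D$ is a Jordan domain with analytic boundary. Its {\it plaques} are the sets $\oD\times\{t\}$, and its {\it side} is $\partial D\times T$. The interior $\Int T$ is taken in $S$. We often use the following remark: a connected subset of a leaf that meets a plaque and misses the side lies inside this plaque.

A {\it transversal} $P$ is a finite disjoint union of compact sets $\{p_i\}\times T_i$, each lying in a chart. Put $P^\circ=\bigcup\{p_i\}\times\Int T_i$ and $\mu(P)=\sum\mu(T_i)$. The points of $P$ on a leaf are uniformly separated. A set $K$ {\it pierces} the box $\oD\times T$ if for each $t_0\in T$ there is $p\in D$ such that $(p,t)\in K$ for all $t$ near $t_0$.

\begin{Lem}\label{pins}
Let a line bundle $L$ and finitely many boxes be given, and let $Y$ be a closed set containing none of their plaques. Then there are a transversal $P\subset X\setminus Y$, over which $L$ is trivial, and a compact set $K\subset P^\circ$ piercing all the boxes. If $\dim X<\infty$, we may require $\mu(P)\le C|\mu|$, with $C$ independent of $L$, $Y$ and $\mu$.
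\end{Lem}

\bpr Consider one box $\oD\times T$ and fix a compact neighbourhood $T^*$ of $T$. Each $t\in T$ has a neighbourhood $V\subset T^*$ such that, for some disc $D'\subset D$, the set $D'\times V$ misses $Y$ and $L$ is trivial over it. Cover $T$ by the interiors of finitely many compact sets $V_j$ inscribed in these neighbourhoods. Take distinct points $p_j$ in the corresponding discs, put $P=\bigcup\{p_j\}\times V_j$, and obtain $K$ by shrinking the $V_j$ slightly. If $\dim X=n<\infty$, choose the cover of multiplicity at most $n+1$. Then $\mu(P)\le(n+1)\mu(T^*)$. Now add $P$ to $Y$ and pass to the next box.\bs

\begin{Lem}\label{gen}
A generic continuous section of $L$, in the sense of Baire, has a zero set $Z$ with the following properties:

a) $Z$ meets each leaf in a totally disconnected set;

b) if $\dim X=n<\infty$ and $W$ is a given closed set, nowhere dense in each leaf, then $Z\cap W$ has at most $n$ points inside each plaque of a given finite family of boxes.
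\end{Lem}

\bpr We may work in one box $\oD\times T$ over which $L$ is trivial, since a small change of a section on a closed set extends to a small change on $X$.

a) Fix $\delta>0$. The condition that $Z$ contain no continuum of diameter at least $\delta$ lying in a plaque is open. To see that it is dense, approximate the section by a polynomial $p(z,\bar z,t)$ of degree less than some $k$ in $z,\bar z$, and add $\e z^k$. The curve $p(z,w,t)+\e z^k=0$ and its image under $(z,w)\mapsto(\bar w,\bar z)$ have no common points at infinity. Hence the new section has finitely many zeros in each plaque.

b) Fix disjoint closed discs $E_0,\dots,E_n\subset D$. Consider the condition: for every $t$, some $E_j\times\{t\}$ misses $Z\cap W$. It is open. Countably many choices of discs suffice, so it remains to prove that it is dense.

For a fixed $t$, approximate the section on the plaque by a polynomial in $z,\bar z$ with finitely many zeros. A small shift in $z$ moves these zeros off $W$. The same function serves for all nearby $t$. Since $\dim T\le n$, we can cover $T$ by compact sets inscribed in these neighbourhoods and forming $n+1$ finite families, each of pairwise disjoint sets. For each set $V$ of the $j$-th family, replace the section on $E_j\times V$ by the corresponding function.\bs

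\sect{\S2. Sections with prescribed zeros and the Mittag-Leffler construction}

The next proof uses two familiar devices: peak sections, and the solution of the $\db$-equation by the maximum principle. Compare \cite{Gr}, \cite{De}, \cite{T1}.

\begin{Pro}\label{zeros}
For each $M\ge1$ there is a constant $C_M$, depending only on $M$, with the following property. Let $P$ be a transversal over which $L$ is trivial, and let $K\subset P^\circ$ be a compact set meeting every leaf. Suppose that
\begin{equation}\label{big}
\deg_\mu(L\otimes TX)>C_M\,\mu(P)\quad\text{for all }\mu,
\end{equation}
where $TX$ is the tangent bundle of the leaves. Then $L$ has a divisorial section with a zero of order $M$ at each point of $K$.
\end{Pro}

\bpr We shall choose $R=R(M)>2$ below; put $C_M=(R+1)^2$ and $E=L\otimes TX$. After affine changes of $z$, the pieces of $P$ are the central sets $\{0\}\times T_i$ of disjoint boxes $\{|z|\le R+1\}\times T_i$. Let $dA$ be the Euclidean area form in these coordinates.

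{\it The connection.} Take continuous functions $\beta,\beta':P\to[0,1]$ supported in $P^\circ$, with $\beta'=1$ near $K$ and $\beta=1$ on $\supp\beta'$. Let $b\ge0$ be a smooth 2-form supported in $|z|<R$ with integral $2\pi C_M$. By (\ref{big}) and Proposition \ref{sul}, the bundle $E$ has a unitary connection with $\omega=i\Theta>\beta b$ on $X$.

Let $0\le\chi\le1$ be a cutoff supported in $|z|<R+1$ and equal to 1 for $|z|\le R$. Let $b'\ge0$ be a smooth form with integral 1 supported in $R<|z|<R+1$. Over $\supp\beta'$ we have $\lambda(t)=\int\chi(\omega-2dA)>0$. The form $\chi(2dA-\omega)+\lambda b'$ has zero integral on each plaque, so it equals $d\alpha$ for a smooth form $\alpha$ supported in $|z|<R+1$. Change the connection so as to add $d(\beta'\alpha)$ to $\omega$. Then still $\omega>0$, and $\omega=2dA$ for $|z|\le R$ and $t$ near $K$.

The connection $\nabla=\nabla'+\db$ makes $E$ a holomorphic bundle. Parallel transport along the radii gives a holomorphic frame $e$ with $|e|^2=e^{-|z|^2}$ for $|z|\le R$ and $t$ near $K$. Sections of $L$ are $(1,0)$-forms with values in $E$.

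{\it The $\db$-equation.} Give the leaves the conformal metric with area form $\omega$, and let $\Delta$ be the Laplacian of the connection. For a section $v$ of $E$ we have $\db\nabla'v=\frac i2(\Delta v-v)\omega$. We claim that for each smooth section $w$ there is a smooth $v$ with
\begin{equation}\label{eq}
\Delta v-v=w,\qquad \sup|v|\le\sup|w|.
\end{equation}
Any solution satisfies $\frac12\Delta|v|^2\ge|v|^2-|v||w|$. So we obtain (\ref{eq}) on each leaf, directly if the leaf is compact, and otherwise as a limit of solutions of Dirichlet problems. By interior estimates all derivatives of $v$ are uniformly bounded. It remains to check that $v$ is continuous on $X$.

Let $\delta(x)$ be the diameter of the set of limit values of $v$ at $x$. This function is upper semicontinuous, so it has a maximum point $x_0$. Passing to limits from nearby plaques, we get two solutions $v_1,v_2$ on a plaque through $x_0$ such that $|v_1-v_2|\le\delta(x_0)$, with equality at $x_0$. Since $\frac12\Delta|v_1-v_2|^2\ge|v_1-v_2|^2$, we have $\delta(x_0)=0$. The claim follows.

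{\it Interpolation.} Let $J(z,t)$, $t\in K$, be a polynomial in $z$ of degree at most $M$ with continuous coefficients, and let $\|J\|$ be their maximal modulus. Extend it, with the same norm, to a polynomial supported near $K$. Put $\tau=\chi_1Je\,dz$, where $\chi_1(z)$ is a cutoff with $|\nabla\chi_1|\le2$, supported in $|z|<R$ and equal to 1 for $|z|\le R-1$. Then $\db\tau=\frac i2w\omega$ with
$$
|w|\le C\,R^Me^{-(R-1)^2/2}\|J\|,\qquad C=C(M).
$$
If $v$ solves (\ref{eq}), then $\s_J=\tau-\nabla'v$ is holomorphic. For $t\in K$ and $|z|<1$ we have $w=0$, and the operator $\Delta$, written in the frame $e$, is a fixed one. Hence the Taylor coefficients of $\nabla'v/(e\,dz)$ up to order $M$ are at most $C(M)\sup|w|$. Choose $R$ so large that this is at most $\|J\|/2$.

Thus the $M$-jet of $\s_J$ on $K$ differs from $J$ by at most $\|J\|/2$, and $\sup|\s_J|\le{\rm const}\,\|J\|$. Successive corrections give a holomorphic section with the jet $z^M$ at every point of $K$. It vanishes identically on no leaf, so it is divisorial.\bs

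The terms of lower order at a multiple pole may be changed without losing the pole. We use this freedom to make a map holomorphic.

\begin{Pro}\label{ML}
There are a finite family $\mathcal A$ of boxes and an integer $m$, depending only on $X$, with the following property. Let $s$ be a system such that $s_0$ is divisorial and has zeros of order greater than $m$ on a set piercing all boxes of $\mathcal A$. Then $[s]$ is homotopic to a nondegenerate holomorphic map.

For a free minimal flow one can take $m=2$, and $\mathcal A$ may consist of any single box with nonempty interior.
\end{Pro}

\bpr Declare the sections $u$ in the local factorizations $s_0=Qu$ to be holomorphic. This defines a holomorphic structure on $L$ in which $s_0$ is holomorphic. Let $A$ be the zero set of $s_0$. It is enough to approximate each $s_j$, $j\ge1$, uniformly on $A$ by holomorphic sections on $X$. Indeed, the linear homotopy is then a deformation. The resulting map is nondegenerate because $s_0$ has an isolated zero on each leaf.

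Cover $A$ by the interiors of small boxes whose sides miss $A$ and on which $s_j$ is within $\e$ of a holomorphic section. In each box take a function $\beta(t)\chi(z)\ge0$ supported in the interior, with $\chi=1$ near the part of $A$ in the box, so that the sum of these functions is positive on $A$. Dividing by the sum, we get a partition of unity near $A$ which is locally constant on the leaves. It gives a smooth section $\tau$ on $X$ that is holomorphic near $A$ and is within $\e$ of $s_j$ on $A$.

The form $\eta=\db\tau/s_0$ is continuous. We shall find a function $v$ such that
\begin{equation}\label{v}
\db v=\eta\ \text{ off }A,\qquad s_0v\ \text{ is continuous on $X$ and vanishes on }A.
\end{equation}
Then $\tau-s_0v$ is the required section.

Let $\mathcal A$ consist of boxes $\{|z|\le1\}\times T_i$ whose interiors cover $X$ and which lie in charts with $\Delta=\{|z|<7\}$. Fix a subordinate partition of unity $\f_i$, and a cutoff $\chi$ supported in $|z|<6$ and equal to 1 for $|z|\le5$. By hypothesis there are a partition of unity $\psi_{ij}$ on $T_i$ and points $p_{ij}$, $|p_{ij}|<1$, such that $s_0$ has a zero of order greater than $m$ at $(p_{ij},t)$ for $t\in\supp\psi_{ij}$. For a continuous $(0,1)$-form $\zeta$, equal to $\zeta_i\,d\bar z$ in the $i$-th chart, put
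$$
I\zeta=\sum_{i,j}\frac{\chi(z)\psi_{ij}(t)}\pi\int\frac{(\f_i\zeta_i)(w,t)}{z-w}\Big(\frac{w-p_{ij}}{z-p_{ij}}\Big)^m dA(w).
$$
Off $A$ we have $\db I\zeta=\zeta+\mathcal E\zeta$, where $\mathcal E\zeta$ consists of the terms with $\db\chi$. In these terms $|w-p_{ij}|\le2$ and $|z-p_{ij}|\ge4$. So $\|\mathcal E\|\le C2^{-m}$ in the uniform norm, with $C$ independent of $p_{ij}$ and $\psi_{ij}$. Fix $m$ with $C2^{-m}<1$. Then $v=I(1+\mathcal E)^{-1}\eta$ satisfies (\ref{v}).

Now let $X$ be a free minimal flow, and let $s_0$ have zeros of order at least 3 on a small open cross-section $V$. The map $\C\times V\to X$, $(z,t)\mapsto t+z$, is a surjective local homeomorphism. Hence there is a continuous function $\f$ with compact support in $\C\times V$ whose sum over each fibre equals 1. Identify $\eta$ with its coefficient and put
$$
v(x)=\sum_{t+z=x}\frac1\pi\int\frac{w^2\f(w,t)\,\eta(t+w)}{z^2(z-w)}\,dA(w).
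$$
The points $z$ in the sum are uniformly separated and the terms are $O(|z|^{-3})$ at infinity. So the tails of the series converge uniformly, and (\ref{v}) holds.\bs

\sect{\S3. Removal of the points of indeterminacy}

Let $s$ be a system and $\s$ a divisorial section. We may replace $s_0$ by $\s$ everywhere except near the zeros of $s_1$. If these zeros can be enclosed in discs, and $\s$ has many zeros in each disc, then Theorem S repairs the system inside the discs. The difficulty is that the discs cannot be chosen continuously across the leaves. We overcome it by using discs that are nested or disjoint.

\begin{Def}
A compact set $Y\subset X$ is thin if each of its points is interior to a box $\oD\times T$ whose side misses $Y$ and whose fibres $Y_t=\{z\in D:(z,t)\in Y\}$ do not separate the plane.
\end{Def}

A closed set that is totally disconnected in each leaf is thin.

\begin{Pro}\label{key}
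Let $Y$ be thin, $U$ an open neighbourhood of $Y$, and $L$ a line bundle. There is a finite family $\mathcal B$ of boxes, with sides missing $Y$, that has the following property. Let $s$ be a system in a power of $L$ with $\{s_1=0\}\subset Y$. Let $\s$ be a divisorial section of the same bundle, with at least $M\ge1$ zeros inside each plaque of $\mathcal B$ that meets $Y$.

a) If $M>\dim X$, then $s$ can be deformed so that $s_0$ is divisorial and equals $\s$ outside a compact subset of $U$.

b) In any case, the conclusion of a) holds for $s^k$ and $\s^k$ with some $k\ge1$.
\end{Pro}

Zeros are counted with multiplicities. We first prove two lemmas.

Let $D$ be the unit disc. Denote by $\mathcal M_d$ the space of continuous maps $s=(s_0,s'):\oD\to(\C\times\C^N)\setminus\{0\}$ such that $s_0$ has no zeros on $\partial D$ and has winding number $d$ there. Denote by $\mathcal R_d$ the space of triples $(Q,u,s')$, where $Q$ is a monic polynomial of degree $d$ with all roots in $D$, the function $u:\oD\to\C^*$ is continuous, and $s':\oD\to\C^N$ is continuous and nonzero at the roots of $Q$. Both spaces are open subsets of Banach spaces. The formula $s=(Qu,s')$ maps $\mathcal R_d$ to $\mathcal M_d$. We call a family in $\mathcal M_d$ {\it factorized} if it lifts continuously to $\mathcal R_d$.

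\begin{Lem}\label{disc}
Let $T_1\subset T$ be compact metric spaces, $d\ge1$, and let $s:T\to\mathcal M_d$ be factorized over $T_1$. If $d>\dim T$, there is a homotopy of $s$ which is fixed on $\partial D$, is factorized over $T_1$, and ends with a family factorized over $T$. For arbitrary $T$ the same holds for $s^k$ if $k$ is large.
\end{Lem}

\bpr We first show that $\mathcal R_d\to\mathcal M_d$ is $d$-connected. The group $C(\oD,\C^*)$ acts on both spaces by multiplication and makes them principal bundles. So it suffices to treat the quotients. These are the space $\mathcal R_d'$ of pairs $(Q,s')$ and the space $\mathcal M_d'$ of maps $(\oD,\partial D)\to(\PP^N,\C^N)$ of degree $d$, where $\C^N=\{w_0\ne0\}$.

Let $\Omega_d'\subset\Omega_d$ and $\Rat_d'\subset\Rat_d$ consist of the maps that take $\{|z|\ge1\}$ into $\C^N$. Dilations of $z$ show that both inclusions are weak equivalences. The restriction $\Omega_d'\to\mathcal M_d'$ is an equivalence because $\C^N$ is convex.

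Next, $\Rat_d'$ is the set of those $(Q,s')\in\mathcal R_d'$ for which $s'$ is a polynomial of degree less than $d$. Consider a compact family in $\mathcal R_d'$. For each value of the parameter, interpolate $s'$ at the distinct roots of $Q$. The same polynomial approximates $s'$ at the roots for nearby values of the parameter. A partition of unity then gives a polynomial family that is close to $s'$ at all the roots. The linear homotopy to it stays in $\mathcal R_d'$, and keeps in $\Rat_d'$ the members that were there. So $\Rat_d'\to\mathcal R_d'$ is a weak equivalence. By Theorem S, the map $\mathcal R_d'\to\mathcal M_d'$ is $d$-connected.

Our spaces are open in Banach spaces. Therefore, after a small homotopy factorized over $T_1$, the family and its lift factor through the nerves of a fine finite cover of $T$ and of its trace on $T_1$. So we may assume that $(T,T_1)$ is a pair of finite polyhedra, without raising the dimension. If $d>\dim T$, connectivity gives the desired homotopy, apart from the condition on $\partial D$. In general, pass to $s^k\in\mathcal M_{kd}$ with $kd$ greater than the dimension of the polyhedron.

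It remains to fix the boundary values of a homotopy $s_\tau=(s_{\tau,0},s'_\tau)$, $0\le\tau\le1$, starting at $s$. On $\partial D$ put
$$
a_\tau=\log(s_0/s_{\tau,0}),\qquad w_\tau=s'/s_0-s'_\tau/s_{\tau,0},
$$
where the logarithm vanishes for $\tau=0$. Extend $a_\tau$ and $w_\tau$ harmonically to $D$, and replace $s_\tau$ by $e^{a_\tau}(s_{\tau,0},\,s'_\tau+w_\tau s_{\tau,0})$. This homotopy is constant on $\partial D$ and has all the other properties.\bs

\begin{Lem}\label{box}
Let $\oD\times T$ be a box over which $L$ is trivial, and let $T'\subset\Int T$ be compact. Let $s$ be a system such that $s_0$ equals a divisorial section $\s$ near the side. Let $O\subset T$ be relatively open. Suppose that $\s$ has at least $M\ge1$ zeros in $D\times\{t\}$ for $t\in O$, and that $s_0$ is divisorial at all points of $\oD\times(T\setminus O)$.

If $M>\dim X$, then a deformation supported in a compact subset of $D\times O$ makes $s_0$ divisorial at all points of $\oD\times T'$. In any case this holds for some power of $s$.
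\end{Lem}

\bpr By a conformal map we may take $D$ to be the unit disc. Let $G$ be the set of $t\in T'$ whose plaque contains a point where $s_0$ is not divisorial. It is compact and lies in $O$. Choose finitely many compact sets $V_i'\subset\Int V_i$, $V_i\subset O\cap\Int T$, and radii $r_1\le r_2\le\dots<1$ as follows. The interiors of the $V_i'$ cover $G$. On $\{|z|=r_i\}\times V_i$ the section $s_0=\s$ has no zeros and has a constant winding number, at least $M$.

Put $H_0=T'\setminus\bigcup\Int V_i'$ and $H_i=H_{i-1}\cup V_i'$. The section $s_0$ is divisorial over $H_0$. Suppose it has been made divisorial over $H_{i-1}$, and hence over a closed neighbourhood $H$ of this set, with no change in $|z|\ge r_i$. Then $s$, as a family on $|z|\le r_i$ with parameter in $V_i$, is factorized over $H\cap V_i$. Apply Lemma \ref{disc}. For each $t$, stop the homotopy at the time $\beta(t)$, where $\beta$ is supported in $\Int V_i$ and equals 1 near $V_i'$. Now $s_0$ is divisorial over $H_i$. The last set $H_i$ contains $T'$.

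If the inequality $M>\dim X$ is not available, raise the whole system to a suitable power before each step.\bs

\noindent{\bf Proof of Proposition \ref{key}.} {\it Construction of the boxes.} Take boxes $C_a=\oD_a\times T_a$, $a=1,\dots,p$, as in the definition of a thin set, with $L$ trivial over them. Choose them, and compact sets $T_a'\subset\Int T_a$, so that the sets $D_a\times\Int T_a'$ cover $Y$. Shrink $U$ so that it lies in their union and misses the sides of all $C_a$.

We define open neighbourhoods $U=U_p\supset\dots\supset U_0$ of $Y$ by descending induction. Suppose $U_a$ is given. Divide the plane into closed squares $q$ of side $\e$, and use a product metric on $\C\times T_a$. For $0<\rho<\e$ let $E(t,\rho)$ be the union of the squares with
\begin{equation}\label{sq}
\dist(q\times\{t\},\,Y\cap C_a)\le\rho,
\end{equation}
together with the bounded components of its complement. If $\e$ is small, then
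$$
E(t,\rho)\times\{t\}\subset U_a\cap(D_a\times T_a)\quad\text{for all }t\in T_a .
$$
Indeed, otherwise points of such sets, with $\e\to0$, would tend to a point $(z,t)\notin Y\cap C_a$. Since $Y_t$ does not separate the plane, a small disc about $z$ is joined to infinity by a path missing $Y_t$. For small $\e$ and parameters near $t$, no square (\ref{sq}) meets this disc or this path. This is a contradiction.

For each $t\in T_a'$ choose $\rho$ so that equality holds in (\ref{sq}) for no square. Then $E(\cdot,\rho)$ is constant near $t$. By compactness we get compact sets $V_j'\subset\Int V_j$, $V_j\subset T_a$, and numbers $\rho_1\le\dots\le\rho_l$, such that the $V_j'$ cover $T_a'$ and $E(t,\rho_j)=E_j$ for $t\in V_j$. If $i<j$ and $V_i\cap V_j\ne\emptyset$, then $E_i\subset E_j$.

The complement of $E_j$ is connected. So $E_j$ has arbitrarily small neighbourhoods $G_j\subset D_a$ that are finite unions of disjoint closed Jordan domains with analytic boundaries. Choosing them in the order $j=l,\dots,1$, we arrange that $G_j\times V_j\subset U_a$, and that $G_i\subset\Int G_j$ whenever $i<j$ and $V_i\cap V_j\ne\emptyset$. Put
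$$
B_{a,j}=G_j\times V_j,\qquad F_{a,j}=\oD_a\times V_j',\qquad R_{a,j}=(\oD_a\setminus\Int G_j)\times V_j,
$$
and $U_{a-1}=U_a\setminus\bigcup_jR_{a,j}$. This is again a neighbourhood of $Y$.

Each $B_{a,j}$ is a disjoint union of boxes over $V_j$. Let $\mathcal B$ consist of all these boxes. Order the pairs $\nu=(a,j)$ lexicographically. The construction gives:

\smallskip
(i) the set $R_\nu$ contains the sides of $B_\nu$, and misses $U_0$ and all earlier sets $B_{\nu'}$;

(ii) a plaque of $B_\nu$ that meets a plaque of an earlier $B_{\nu'}$ contains it;

(iii) a plaque of $\mathcal B$ that meets some $F_\nu$ lies in it;

(iv) the sets $F_\nu$ cover $U$.
\smallskip

\noindent Here (ii) follows from (i), and (iii) holds because $U$ misses the sides of the $C_a$.

{\it The deformation.} Call a plaque of $\mathcal B$ {\it rich} if $\s$ has at least $M$ zeros inside it. The other plaques form a compact set disjoint from $Y$. Take a continuous function $\theta:X\to[0,1]$, equal to 1 on $Y$, whose support lies in $U_0$ and misses this compact set. Replace $s_0$ by $\theta s_0+(1-\theta)\s$. The linear homotopy is a deformation, since $s_1\ne0$ off $Y$.

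We now treat the indices $\nu$ in increasing order, and keep two properties. First, before step $\nu$ we have $s_0=\s$ outside a compact set $H$, which is covered by $\supp\theta$ and by rich plaques of earlier boxes. Second, $s_0$ is divisorial at all points of the earlier sets $F_{\nu'}$.

Consider a box $\oD\times V_j$ of $B_\nu$. By (i), $s_0=\s$ near its side. By (ii), each of its plaques that meets $H$ is rich. Let $O$ be the set of $t\in V_j$ whose plaque is rich and misses all earlier $F_{\nu'}$. It is open in $V_j$. A plaque over $V_j\setminus O$ either misses $H$ or, by (iii), lies in an earlier $F_{\nu'}$. In both cases $s_0$ is divisorial at its points. So Lemma \ref{box} applies with $T'=V_j'$. It changes $s$ only on rich plaques, and not near the earlier sets $F_{\nu'}$.

Do this for each box of $B_\nu$. The rest of $F_\nu$ lies in $R_\nu$, and near it $s_0=\s$ by (i). Thus $s_0$ is divisorial on $F_\nu$, and both properties persist. After the last step $s_0$ is divisorial everywhere, by (iv). This proves a). For b), replace $s$ and $\s$ by their powers whenever Lemma \ref{box} requires it.\bs

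\sect{\S4. Existence of holomorphic maps and the Oka principle}

In the first theorem there is no restriction on the dimension of $X$, on its leaves, or on its holonomy.

\begin{Th}\label{exist}
For a lamination $X$ and $N\ge1$ the following conditions are equivalent:

a) there is a nondegenerate holomorphic map $X\to\PP^N$;

b) there is a positive class $c\in H^2(X,\Q)$ with $c^{N+1}=0$;

c) there is a continuous map $g:X\to\PP^N$ with $\deg_\mu g>0$ for all $\mu$.
\end{Th}

\bpr a)$\Rightarrow$b). Take the pull-back of the hyperplane class. It is positive, since the pull-back of the Fubini--Study form is positive outside a discrete subset of each leaf.

b)$\Rightarrow$c). It suffices to find $g$ such that $c_1(g^*\mathcal O(1))$ is rationally a positive multiple of $c$. By continuity of \v Cech cohomology, $c$ comes from a class on a finite polyhedron whose $(N+1)$-th power vanishes. So in this step we may take $X$ to be a finite polyhedron.

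The map $[w_0:\dots:w_N]\mapsto[w_0^k:\dots:w_N^k]$ multiplies $H_{2j}(\PP^N)$ by $k^j$. Hence the telescope of these maps, $k=2,3,\dots$, is the rationalization of $\PP^N$ \cite{Su1}. It has only two nonzero homotopy groups, and it is the homotopy fibre of the $(N+1)$-th power map $K(\Q,2)\to K(\Q,2N+2)$. So $c$ lifts to a map of $X$ into the telescope. By compactness the image lies in a finite part, which retracts onto $\PP^N$. This gives $g$.

c)$\Rightarrow$a). Write $g=[s]$ with a system in $L=g^*\mathcal O(1)$. By Lemma \ref{gen}a) we may assume that $Y=\{s_1=0\}$ is totally disconnected in each leaf, hence thin. Take $\mathcal A$ and $m$ from the general case of Proposition \ref{ML}. Lemma \ref{pins} gives a transversal $P'$ missing $Y$ and a set $K'$ piercing $\mathcal A$. Proposition \ref{key} with $U=X\setminus P'$ gives a family $\mathcal B$. Lemma \ref{pins} then gives a transversal $P$ missing $P'$ and a set $K$ piercing $\mathcal B$.

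We have $\deg_\mu L\ge\e|\mu|$, while $|\deg_\mu TX|$ and $\mu(P\cup P')$ are at most ${\rm const}\,|\mu|$. So (\ref{big}) holds for $L^k$, $P\cup P'$ and $M=m+1$ if $k$ is large. Thus $L^k$ has a divisorial section $\s$ with zeros of order $m+1$ on $K\cup K'$. Apply Proposition \ref{key}b) to $s^k$ and $\s$. We obtain a system whose first section is divisorial and equals a power of $\s$ near $K'$. Proposition \ref{ML} completes the proof.\bs

In finite dimension we can avoid taking powers, and so keep the homotopy class.

\begin{Th}\label{oka}
Let $X$ be a lamination of finite dimension. There is a constant $\kappa=\kappa(X)$ such that every continuous map $g:X\to\PP^N$ with
$$
\deg_\mu g>\kappa|\mu|\quad\text{for all }\mu
$$
is homotopic to a nondegenerate holomorphic map.

If $X$ is a free minimal flow, then $g$ is homotopic to a nondegenerate holomorphic map if and only if $\deg_\mu g>0$ for all $\mu$.
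\end{Th}

\bpr The idea is to attach the zeros of $s_1$ to a sparse transversal, so that $\s$ has to vanish only there. Let $n=\dim X$, $L=g^*\mathcal O(1)$ and $g=[s]$. Distances $d$, balls and components are taken in the leaves.

{\it Choice of the transversal.} We use a number $r>0$ and put $\rho=5nr$. In the general case fix $\mathcal A$ and $m$ as in Proposition \ref{ML}. Take $r$ so small that all balls of radius at most $10\rho$ are strictly convex discs lying inside the plaques of a fixed finite family of boxes, and that all plaques of $\mathcal A$ have diameter greater than $8\rho$. Apply Lemma \ref{pins} to a fixed cover of $X$ by boxes with plaques of diameter less than $r$. We get a transversal $P$ and a compact set $K\subset P^\circ$ such that every point of $X$ is within $r$ of $K$. Moreover $\mu(P)\le C|\mu|$, with $C$ independent of $g$.

For a free minimal flow fix a large $R$. Take $P=\{0\}\times T$ in a chart of radius $R$, with $L$ trivial over $P$, and a compact set $K\subset P^\circ$ with nonempty interior in $P$. Then $\mu(P)\le|\mu|/\pi R^2$. By minimality every point is within some distance $r$ of $K$. The condition on balls holds for this $r$, because the flow is free.

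{\it The walls.} Take a continuous function $h:P\to[0,2r]$, equal to 0 on $K$ and to $2r$ on $P\setminus P^\circ$. Put
$$
\psi(x)=\min\{d(x,p)+h(p):\ p\in P\text{ lies on the leaf of }x\}.
$$
Call $p$ a {\it centre} of $x$ if it gives the minimum. Since $\psi\le r$, a centre is within $r$ of $x$ and belongs to the compact set $K_1=\{h\le r\}\subset P^\circ$. The function $\psi$ is 1-Lipschitz on the leaves. It is lower semicontinuous on $X$ because $P$ is compact, and upper semicontinuous because the centres lie in $P^\circ$. So the relation ``$p$ is a centre of $x$'' is closed.

The set $W$ of points with more than one centre is therefore closed. It is nowhere dense in each leaf. Indeed, for $p\ne p'$ the gradients of $d(\cdot,p)$ and $d(\cdot,p')$ in a convex ball agree only on the geodesic through $p$ and $p'$. By Lemma \ref{gen}b), after a small change of $s_1$ its zero set $Z$ satisfies
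\begin{equation}\label{few}
Z\cap W\text{ has at most $n$ points in each ball of radius }10\rho .
\end{equation}

{\it The stars.} The {\it star} of $p$ is the union of the geodesic segments $[x,p]$ over all $x\in Z$ with centre $p$. The union $Y_0$ of all stars is compact and contains $Z$. We claim that its components have diameter less than $\rho$.

If $p$ is a centre of $x$, it is a centre of each $y\in[x,p]$, and $\psi(x)=d(x,y)+\psi(y)$. Hence every centre of $y$ is also a centre of $x$. It follows that a star which meets another star contains a point of $Z\cap W$.

The stars on a leaf form a locally finite family of compact connected sets of diameter at most $2r$. So in a component of diameter at least $\rho$, every point is within $2r$ of $Z\cap W$. Such a component has points at distances $0,5r,\dots,5nr$ from one of its points. They give $n+1$ distinct points of $Z\cap W$, contrary to (\ref{few}). The claim is proved.

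{\it The thin set.} On each leaf add to $Y_0$ all components of its complement that have diameter at most $2\rho$. Call the result $Y$. A point outside $Y$ lies on a continuum of diameter greater than $2\rho$ that misses $Y_0$ and lies in a plaque. This persists on nearby plaques, so $Y$ is closed.

Let $x\in Y$. Consider the closed ball of radius $2\rho$ about $x$, together with the components of $Y_0$ that meet it. This is a continuum in the ball of radius $3\rho$, at a positive distance from the rest of $Y_0$ on the leaf. Surround it by an analytic Jordan curve that misses $Y_0$ and lies in the ball of radius $4\rho$. The curve has diameter greater than $2\rho$, so it misses $Y$. Thickening the enclosed disc transversally, we get a box around $x$ whose side misses $Y$.

Suppose a fibre $Y_t$ of this box has a bounded complementary component. This is a component of the complement of $Y_0$ in the leaf, of diameter greater than $2\rho$. Its outer boundary is a continuum in $Y_0$, and so lies in a ball of radius $\rho$. The ball is a disc, so it contains the whole component, which is impossible. Thus $Y$ is thin, and its components have diameter at most $8\rho$. Each component of $Y$ contains a star, and hence a point of $K_1$.

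{\it Conclusion.} In the general case Lemma \ref{pins} gives a transversal $P'$ missing $Y\cup P$, and a set $K'$ piercing $\mathcal A$. Again $\mu(P')\le C|\mu|$, with $C$ independent of $g$. For a flow put $m=2$ and choose $P'$, $K'$ in $X\setminus(Y\cup P)$ in the same way as $P$, $K$. Then $K'$ pierces a box with nonempty interior.

Put $M=\max(m,n)+1$. Inequality (\ref{big}) holds for $P\cup P'$ if $\deg_\mu g>\kappa|\mu|$ with a suitable $\kappa=\kappa(X)$. For a flow the bundle $TX$ is trivial, and $\deg_\mu g\ge\e|\mu|$. In this case (\ref{big}) holds if at the start we take $R$ with $2C_M/\pi R^2<\e$.

By Proposition \ref{zeros}, $L$ has a divisorial section $\s$ with zeros of order $M$ on $K_1\cup K'$. If a plaque meets $Y$ and its boundary misses $Y$, it contains a point of $K_1$ inside. So Proposition \ref{key}a) applies with $U=X\setminus P'$, and then Proposition \ref{ML} gives the holomorphic map. Necessity of the condition for flows was shown in the proof of Theorem \ref{exist}.\bs

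\begin{Cor}
A lamination without invariant transverse measures has a nondegenerate holomorphic map to $\PP^1$. If its dimension is finite, every continuous map to $\PP^N$ is homotopic to a nondegenerate holomorphic one.
\end{Cor}

\bpr Take $c=0$ in Theorem \ref{exist}. The condition of Theorem \ref{oka} is empty.\bs

\sect{\S5. Description of the hulls of normal functions}

A flow $X$ has {\it finite mean dimension} \cite{Gr} if there is a constant $C$ with the following property. For every $\e>0$ and all large $\ell$, there is a finite open cover of $X$ whose nerve has dimension at most $C\ell^2$ and whose sets have diameter less than $\e$ in the metric $\max_{|z|\le2\ell}\dist(x+z,y+z)$.

\begin{Th}\label{hull}
A free minimal flow $X$ is isomorphic to the hull of a normal meromorphic function if and only if

a) $X$ has finite mean dimension, and

b) there is a positive class $c\in H^2(X,\Q)$ with $c^2=0$.

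\noindent Every such function is of the first category.
\end{Th}

For a holomorphic map $f:X\to\PP^1$ write $f_x(z)=f(x+z)$. Theorem \ref{exist} gives a nondegenerate $f$, and we have to make the map $x\mapsto f_x$ injective. We shall record the point $x$ in the principal parts of the function.

The functions $f_x$ are normal and of the first category. We use three properties of such functions (\cite{F}, \S1), which hold uniformly in $x$. The number of poles in a unit disc is bounded. Every disc of some radius $R_0$ contains a pole. Outside the $\delta$-neighbourhood of the poles the function is bounded, and for small $\delta$ the components of this neighbourhood have bounded diameters.

Let $\nu(x)$ be the order of the pole of $f$ at $x$, and $\nu(x)=0$ if $f(x)\ne\infty$. For a continuous map $\f=(\f_1,\dots,\f_q):X\to\R^q$ put $k=q+6$ and
\begin{equation}\label{F}
F_x(z)=f_x(z)^k+\sum_{a\in\C}\nu(x+a)\sum_{j=1}^q\frac{\f_j(x+a)}{(z-a)^{j+2}} .
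\end{equation}

\begin{Lem}\label{code}
Formula (\ref{F}) defines a nondegenerate holomorphic map $F:X\to\PP^1$, which depends continuously on $\f$. If $F_x=F_y$, then $f_x^k=f_y^k$, and $\f(x+a)=\f(y+a)$ at all poles $a$ of $f_x$.
\end{Lem}

\bpr Clearly $F_x(z)=F_{x+z}(0)$. The tails of the series converge uniformly. By Hurwitz' theorem its sum at $z=0$ is continuous in $(\f,x)$ wherever $f(x)\ne\infty$. The spherical derivative of $f_x$ is bounded, so the distance from $0$ to the nearest pole is at least ${\rm const}/(1+|f(x)|)$. Hence the sum is $O(\|\f\|(1+|f(x)|)^{q+2})$. This gives continuity at the poles as well. The order of the pole of $F$ is $k\nu$.

Let $F_x=F_y$. Then $f_x$ and $f_y$ have the same poles with the same orders. At a pole of order $\nu$ the function $(f_x/f_y)^k-1$ vanishes to order at least $k\nu-q-2$. Therefore the Wronskian $f_x'f_y-f_xf_y'=f_y^2(f_x/f_y)'$ vanishes there to order at least $(k-2)\nu-q-3\ge1$. So it is entire. It is bounded outside the $\delta$-neighbourhood of the poles, hence everywhere by the maximum principle. Having zeros, it vanishes identically. Thus $f_x/f_y$ is constant, and $f_x^k=f_y^k$. It remains to compare the principal parts in (\ref{F}).\bs

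The next lemma gives disjoint discs in which the information will be stored. It is proved by contracting weighted Voronoi cells towards their centres, a device that goes back to Y.~Gutman, E.~Lindenstrauss and M.~Tsukamoto \cite{GLT}.

\begin{Lem}\label{tower}
Let $X_1$ be a free minimal flow and $\ell>0$. There are finitely many compact sets $\Sigma_v\subset X_1$, indexed by points $v\in\ell\Z^2\subset\C$, such that

a) every point of $X_1$ has the form $t+v+w$ with $t\in\Sigma_v$, $|w|\le2\ell$;

b) the points $t+w$ with $t\in\Sigma_v$, $|w|\le\ell/4$, are distinct for distinct triples $(v,t,w)$.
\end{Lem}

\bpr Take a small compact cross-section $P$ with $P^\circ\ne\emptyset$, whose points on each orbit are more than $5\ell$ apart. Every point is within some distance $r$ of a compact set $K\subset P^\circ$. Let $h\ge0$ be continuous on $P$, equal to 0 on $K$ and to $2r^2$ on $P\setminus P^\circ$. As in \S4, the function
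$$
\psi(x)=\min\{|z|^2+h(p):\ p\in P,\ p+z=x\}
$$
is continuous. So the set $\Gamma$ of pairs $(p,z)$ with $\psi(p+z)=|z|^2+h(p)$ is compact. Put
$$
\Sigma_v=\{p+v:\ (p,z)\in\Gamma\text{ for some $z$ with }|z-2v|\le2\ell\}.
$$
Then a) holds.

Suppose $p+v+w=p'+v'+w'$, where $(p,z)$ and $(p',z')$ are the corresponding pairs in $\Gamma$ and $|w|,|w'|\le\ell/4$. Then $p'=p+b$ with $b=v+w-v'-w'$, and $|z-z'-2b|\le5\ell$. By the definition of $\Gamma$,
$$
|z|^2+h(p)\le|z-b|^2+h(p'),\qquad |z'|^2+h(p')\le|z'+b|^2+h(p).
$$
Adding these, we get $|b|^2\ge{\rm Re}\,\bar b(z-z')\ge2|b|^2-5\ell|b|$. So $|b|\le5\ell$, which forces $b=0$. Then $p=p'$, $v=v'$ and $w=w'$.\bs

\noindent{\bf Proof of Theorem \ref{hull}. Necessity.} The functions with a given bound for the spherical derivative form a flow of finite mean dimension \cite{Gr}, \cite{T2}. This gives a). A free hull contains no constants, so the function is of the first category, and evaluation at $0$ is a nondegenerate holomorphic map. Theorem \ref{exist} gives b).

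\medskip
\noindent{\bf Sufficiency.} By Theorem \ref{exist} there is a nondegenerate holomorphic map $f:X\to\PP^1$. We first get rid of periods. Let $x_0$ be a pole, and apply Lemma \ref{code} with $q=1$ and $\f=\dist(\cdot,x_0)$. If $F_{x_0+\tau}=F_{x_0}$, then $\f(x_0+\tau)=0$, so $\tau=0$. By minimality no $F_x$ has a period. Replace $f$ by this $F$.

Let $C$ be the constant in the definition of mean dimension. There is $\gamma>0$ such that, for large $\ell$, the disc $|z|\le\ell/4$ contains $l\ge\gamma\ell^2$ disjoint closed discs $E_1,\dots,E_l$ of radius $R_0$. Fix $q$ with
\begin{equation}\label{q}
(q-2)\gamma>4C,
\end{equation}
and put $\pi(x)=f_x^k$, where $k=q+6$. If $\tau$ is a period of $f_x^k$, then $k\tau$ is a period of $f_x$. So $X_1=\pi(X)$ is a free minimal flow.

We now use the Baire scheme of the embedding theorems of mean dimension theory \cite{Li}, \cite{GLT}. Let $\mathcal O_\e$ be the set of $\f\in C(X,\R^q)$ such that $F_x\ne F_y$ whenever $\pi(x)=\pi(y)$ and $\dist(x,y)\ge\e$. By compactness it is open. Suppose it is dense for every $\e$. Then some $\f$ belongs to all the sets $\mathcal O_\e$, and by Lemma \ref{code} the map $x\mapsto F_x$ is injective. This map is an isomorphism of $X$ onto the hull of any $F_x$.

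It remains to prove density. Fix $\f$ and $\delta>0$. Decrease $\e$ so that $\f$ oscillates by less than $\delta$ on sets of diameter less than $\e$. For large $\ell$ take a cover $\{U\}$ as in the definition of mean dimension. Let $\mathcal K$ be its nerve, realized in the standard simplex, and let $\lambda=(\lambda_U):X\to\mathcal K$ be a subordinate partition of unity. Choose smooth maps $\f_U:\C\to\R^q$ with $|\f_U(z)-\f(x+z)|<2\delta$ for $x\in U$ and $|z|\le2\ell$. For $\xi=(\alpha,\beta)\in\mathcal K\times\mathcal K$ put
$$
G_i(\xi,z)=\sum_U\alpha_U\f_U(z)+\Lambda_i\xi,\qquad i=1,\dots,l,
$$
where the $\Lambda_i$ are linear maps to $\R^q$. Consider the equations
\begin{equation}\label{G}
G_i(\xi,z_i)=G_i(\xi',z_i),\qquad i=1,\dots,l,
\end{equation}
with $\xi\ne\xi'$. For fixed $\xi,\xi',z_1,\dots,z_l$ they impose $ql$ independent linear conditions on $\Lambda=(\Lambda_i)$. These variables range over finitely many manifolds of dimension at most $4C\ell^2+2l$, which is less than $ql$ by (\ref{q}). Hence (\ref{G}) has no solution with $\xi\ne\xi'$ for almost every $\Lambda$. Choose such a $\Lambda$ with $|\Lambda_i\xi|<\delta$ on $\mathcal K\times\mathcal K$.

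Take the sets $\Sigma_v\subset X_1$ from Lemma \ref{tower}. For $t\in\pi^{-1}(\Sigma_v)$ and $z\in E_i$ put
$$
\f'(t+z)=G_i\big((\lambda(t),\lambda(t+v)),\,z\big).
$$
By Lemma \ref{tower}b) this defines a continuous map on a compact subset of $X$, and $|\f'-\f|<3\delta$ there. Extend $\f'$ to $X$ with the same bound.

Suppose that $F_x=F_y$ for the map $\f'$. Then $\pi(x)=\pi(y)$. By Lemma \ref{tower}a) we can write $x=t+v+w$ and $y=t'+v+w$, where $\pi(t)=\pi(t')\in\Sigma_v$ and $|w|\le2\ell$. Each disc $E_i$ contains a pole $z_i$ of $f_t$, and $\f'(t+z_i)=\f'(t'+z_i)$ by Lemma \ref{code}. By the choice of $\Lambda$ we get $\lambda(t+v)=\lambda(t'+v)$. So $t+v$ and $t'+v$ lie in one set of the cover, and $\dist(x,y)<\e$. Thus $\f'\in\mathcal O_\e$.\bs

\sect{\S6. Examples}

{\bf Example 1. Almost elliptic functions.} Let $\Gamma$ be a countable dense subgroup of $\R^2$, and let $G$ be the compact group dual to the discrete group $\Gamma$. The characters $e^{i\langle\lambda,z\rangle}$, $\lambda\in\Gamma$, make $G$ a free minimal flow. The action is isometric, so its mean dimension is zero. If $f:G\to\PP^1$ is holomorphic and nondegenerate, each $f_x$ is almost elliptic in the sense of Sunyer-i-Balaguer.

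The ring $H^*(G,\Z)$ is the exterior algebra of $\Gamma$. For the normalized Haar measure, the class $\lambda\wedge\lambda'$ has degree $\det(\lambda,\lambda')/4\pi^2$, and its square is zero. By Theorem \ref{hull}, $G$ is the hull of an almost elliptic function.

If $\Gamma$ has finite rank, Theorem \ref{oka} says more: {\it every continuous map $G\to S^2$ of positive mean degree is homotopic to one given by an almost elliptic function.} For instance, let $G$ be a three-dimensional torus, and let a positive class $c$ be $k$ times a primitive integral class. By Pontryagin's classification there are $2k$ homotopy classes of maps $G\to S^2$ with this $c$. Each contains an almost elliptic function. The case $k=1$ is included, although elliptic functions of order one do not exist. The latter fact also shows that freeness cannot be dropped in the second part of Theorem \ref{oka}.

\medskip
{\bf Example 2. A flow that is not a hull.} The following example is well known (compare \cite{Gh}). Let $X$ be a compact quotient of $SL_2(\C)$ by a lattice. The upper unipotent subgroup acts on $X$ freely and minimally, and the mean dimension is zero because $\dim X<\infty$. The matrix ${\rm diag}(2,1/2)$ acts by a homeomorphism homotopic to the identity. It permutes the orbits and multiplies the transverse Haar measure by a constant different from 1. So every class has degree zero for this measure, and $X$ is not the hull of a normal function.

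\medskip
{\bf Example 3. Positivity alone is not enough in Theorem \ref{exist}.} The fibres of the twistor map $\PP^{2k+1}\to\mathbb{HP}^k$ are projective lines and form a lamination. Its positive classes are the positive multiples of the hyperplane class. So a nondegenerate holomorphic map to $\PP^N$ exists exactly when $N\ge2k+1$.

\medskip
{\bf Question.} Let $X$ be a free minimal flow of finite dimension. Theorem \ref{oka} shows that every component of positive degree in the space of continuous maps $X\to\PP^N$ contains holomorphic maps. Is the space of these holomorphic maps weakly homotopy equivalent to the whole component?

\end{document}
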